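\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\T}{\mathbb{T}^3}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Le}{\mathbf{P}}
\newcommand{\bPi}{\boldsymbol{\Pi}}
\newcommand{\Aa}{\mathcal{A}}
\newcommand{\Bb}{\mathcal{B}}
\newcommand{\Dd}{\mathcal{D}}
\newcommand{\Hh}{\mathcal{H}}
\newcommand{\Nn}{\mathcal{N}}
\newcommand{\Rr}{\mathcal{R}}
\newcommand{\Tt}{\mathcal{T}}
\newcommand{\Yy}{\mathcal{Y}}
\newcommand{\Zz}{\mathcal{Z}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\eps}{\varepsilon}
\newcommand{\les}{\lesssim}
\newcommand{\TV}{\mathrm{TV}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}

\begin{document}

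\title[Navier--Stokes with white noise]{Ergodicity and partial regularity for the three-dimensional Navier--Stokes equations in the full sub-critical regime}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Navier--Stokes equations on the three-dimensional torus,
\[
\partial_t u+u\cdot\nabla u+\nabla\pi=\Delta u+|\nabla|^\theta\xi,\qquad \dv u=0,
\]
where $\xi$ is space-time white noise and $0\le\theta<\frac12$. The upper limit is the threshold of sub-criticality. We construct a Markov process of global weak solutions as a limit of Leray regularisations. This process is strong Feller, has a unique invariant measure, and converges to it exponentially fast in total variation. We also prove a Caffarelli--Kohn--Nirenberg theorem: almost surely, the solution has sub-critical regularity outside a closed set of vanishing one-dimensional parabolic Hausdorff measure.

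Both results come from a normal form in which the small scales are transported by the large ones. The remainder solves the deterministic equations with a stress whose square is bounded pointwise by a Riesz potential of the dissipation, plus a function of time.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Regularity structures \cite{Hai} and paracontrolled distributions \cite{GIP} solve many singular stochastic PDEs for a short time. What happens later depends on the particular non-linearity. For the $\Phi^4$ equation, Chandra, Moinat and Weber \cite{CMW}, building on \cite{MW}, obtained bounds up to the critical dimension from the following principle. One subtracts an expansion that carries the small scales. The remainder then solves the deterministic equation, with its unrenormalised non-linearity, up to terms of lower order which the remainder itself controls locally. The large scales can therefore be treated by a deterministic argument.

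We apply this principle to an equation which has neither a damping term nor a maximum principle, namely
\begin{equation}\label{NS}
du=\big(\Delta u-\Le(u\cdot\nabla u)\big)dt+\sigma\,dW,\qquad \sigma=|\nabla|^\theta\Le,
\end{equation}
on $\T$. Here $W$ is a cylindrical Wiener process on $L^2(\T;\R^3)$, $\Le$ is the projection on divergence-free fields of mean zero, and $\theta\in[0,\frac12)$. Space-time white noise is the case $\theta=0$. Solutions have regularity just below $-\kappa$, where $\kappa=\theta+\frac12$, so their energy is infinite.

For spatially regular noise there are two classical results on the large-scale behaviour of \eqref{NS}, neither of which needs uniqueness. The first is the existence of a strong Feller Markov process of solutions with a unique invariant measure. It is due to Da Prato and Debussche \cite{DD03}, with further developments in \cite{DO,FR08} and exponential mixing in \cite{Oda}. The second is the partial regularity theorem of Caffarelli, Kohn and Nirenberg \cite{CKN}, which Flandoli and Romito \cite{FR02} extended to random forces. See \cite{Agr} for recent bounds on singular times.

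For $\theta=0$, Zhu and Zhu constructed local solutions \cite{ZZ15} and proved the strong Feller property for the process killed at explosion \cite{ZZ17}. Hofmanov\'a, Zhu and Zhu \cite{HZZ} obtained infinitely many global solutions by convex integration. They list as open problems the existence of an invariant measure and the selection of physical solutions. In two dimensions, white noise was treated in \cite{DD02}, and noises of the same regularity in \cite{HR,HZ}. For rougher noise, convex integration gives non-unique stationary solutions \cite{LZ}.

Our main result extends both classical theorems to the whole sub-critical range.

\begin{theorem}[Theorems~\ref{th:erg} and~\ref{th:ckn} below]
Let $\kappa<\alpha<1$. Along a subsequence, the Leray regularisations of \eqref{NS} converge in law to a Markov process of global weak solutions, with state space a Besov space contained in $C^{-\alpha}$. This process is strong Feller and converges exponentially fast in total variation to its unique invariant measure. Almost surely, its trajectory is locally bounded in $C^{-\alpha}$ outside a closed subset of space-time whose one-dimensional parabolic Hausdorff measure is zero.
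\end{theorem}

As for regular noise, we do not prove that weak solutions are unique, and the process may depend on the subsequence. We also do not compare it with the paracontrolled solution of \cite{ZZ15}.

The proof has the following ingredients.
\begin{itemize}
\item We replace the tree expansion of \cite{CMW} by a polynomial in auxiliary fields which are transported by the remainder. Stochastic objects that depend on the solution appear, in a different form, in the work of Bringmann and Cao \cite{BC}.
\item Divergent interactions of high frequencies are removed by solving Poisson equations, as in the It\^o trick of Gubinelli and Jara \cite{GJ}. We iterate this to arbitrary order. No invariant measure is used and no counterterm appears.
\item The stress in the remainder equation obeys the pointwise bound \eqref{fbound}. Its integral gives an energy inequality, and its local form gives partial regularity.
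\item In the normal form, a friction on finitely many auxiliary fields is a Cameron--Martin shift. Letting their number grow in time, as in the method of Lebeau and Robbiano \cite{LR}, we couple two solutions exactly.
\end{itemize}
The plan of proving estimates uniformly in the regularisation and then extracting a Markov limit follows \cite{DD03,DO,Oda}. Our Lyapunov function is modelled on that of Hairer and Zhao \cite{HZ}.

\subsection{Conventions}
Let $\T=(\R/2\pi\mathbb Z)^3$, and let $|\zeta|$ be the distance to the origin. Velocity fields are divergence free and have mean zero. Fix a smooth radial $\chi:\R^3\to[0,1]$ which equals $1$ for $|q|\le1$ and $0$ for $|q|\ge2$. Let $S_k$ be the Fourier multiplier $\chi(2^{-k}q)$, and set
\[
\Pi_j=S_j-S_{j-1},\qquad \tilde\Pi_j=S_{j+1}-S_{j-2},\qquad j\ge0 .
\]
Then $\tilde\Pi_j\Pi_j=\Pi_j$ and $\tilde\Pi_jS_{j-3}=0$. We fix $\alpha\in(\kappa,1)$ and put
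\begin{gather*}
\delta=1-\alpha<\tfrac12,\qquad \eta=\min\{\delta,\alpha-\kappa\},\qquad p\ge 7/\eta\ \text{ an even integer},\\
\beta=\alpha-3/p,\qquad \gamma=\eta-3/p .
\end{gather*}
Thus $\gamma p\ge4$ and $\beta\ge\kappa+\gamma$. We use the norms
\[
\|u\|_{C^{-\alpha}}=\sup_j2^{-\alpha j}\|\Pi_ju\|_\infty,\qquad
\|u\|_\Bb^p=\sum_j\big(2^{-\beta j}\|\Pi_ju\|_p\big)^p .
\]
The state space is the separable space $\Bb$ of velocity fields in $B^{-\beta}_{p,p}$. It satisfies $H^1\subset\Bb\subset C^{-\alpha}\subset H^{-1}$. Total variation distances take values in $[0,1]$.

For $\eps\in(0,1]$ let $\rho$ be the multiplier $\chi(\eps q)$. The Leray regularisation of \eqref{NS} is
\begin{equation}\label{reg}
du=\big(\Delta u-\Le(\rho u\cdot\nabla u)\big)dt+\sigma\,dW,\qquad u(0)=u_0\in\Bb .
\end{equation}
It is locally well posed, pathwise, in $\Bb$ and in $H^{-1}$. Given $\rho u$ it is linear with smooth coefficients, so it can explode only if the $H^{-1}$ norm does. Proposition~\ref{pr:energy} excludes this. We write $u^\eps$ for the solution and $P^\eps_t$ for its transition kernel on $\Bb$. \emph{Constants never depend on $\eps$.}

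\section{Overview}

\subsection{Sub-criticality}
A velocity of size $2^{\alpha l}$ at frequency $2^l$ has Reynolds number $2^{-\delta l}$. A field which is small in $C^{-\alpha}$ is therefore weakly non-linear at every scale. We write $u=v+z$, where $z$ is such a field and $v$ has finite energy.

\subsection{Subtracting the irregular part}
The term $v\cdot\nabla z$ is not of lower order in the energy balance of $v$, so it has to be moved to the equation for $z$. We represent $z$ by a sequence of fields $y_l$, one for each dyadic scale, and let $v$ transport each of them. This preserves their $L^p$ norms, however large $v$ is. Then $z$ is transported up to commutators, which involve only the gradient of $v$.

\subsection{Correctors}
Two modes of frequency $2^k$ produce a stress of size $2^{2\alpha k}$ at low frequencies, and the sum over $k$ diverges. This stress oscillates on the time scale $4^{-k}$. It is thus the time derivative of a corrector of size $2^{(2\alpha-2)k}$, up to terms which are better by a factor $2^{-\eta k}$. After finitely many steps the error is summable.

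\subsection{Outline of paper}
Sections~\ref{s:poly} and~\ref{s:nf} construct the correctors, and Section~\ref{s:rem} derives the remainder equation. Section~\ref{s:main} states the main results and reduces them to four lemmas, which are proved in Section~\ref{s:proofs}. The deterministic estimates are in the appendices.

\section{Local polynomials}\label{s:poly}

Let $\Yy$ be the space of sequences $y=(y_l)_{l\ge0}$ in $L^p(\T;\R^3)$ for which
\[
\|y\|^p=U=\sum_lU_l<\infty,\qquad U_l=\big(2^{-\beta l}\|y_l\|_p\big)^p .
\]
No condition is placed on the spectrum or the divergence of $y_l$. Let $\Yy_R$ be the closed ball of radius $R$. We write $\bPi f=(\Pi_lf)_l$, so that $\|\bPi f\|=\|f\|_\Bb$. We set
\[
\Aa y=(\Aa_ly_l)_l,\qquad \Aa_l=\Delta-c_04^lS_{l-3},
\]
where $c_0>0$ is fixed in Lemma~\ref{l:diss}. The letter $D$ denotes the derivative in $y$.

\subsection{Scale and size}
A \emph{monomial} with \emph{legs} $l_1,\dots,l_n$ is a tensor-valued map
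\[
F(y)(x)=\int_{(\T)^n}K(\zeta)\big[y_{l_1}(x-\zeta_1),\dots,y_{l_n}(x-\zeta_n)\big]\,d\zeta,
\]
where the spectrum of $K$ in the variable $\zeta_i$ lies in $\{|q|\le C2^{l_i}\}$. Constants are the case $n=0$. A \emph{polynomial} is a countable sum of monomials of bounded degree.

\begin{definition}
A polynomial has \emph{scale $m$ and size $L$} if all its legs satisfy $l_i\ge m-C$ and, for every $A$,
\[
\sum_{\rm monomials}2^{\alpha(l_1+\dots+l_n)}\int|K(\zeta)|\,(1+2^m|\zeta|)^A\,d\zeta\le C_AL .
\]
It has \emph{strong size} $L$ if this holds with an extra factor $4^{\max_il_i}$ in the sum. It has \emph{frequency} $\les2^j$, or $\asymp2^j$, if its values have spectrum in a ball, or an annulus, of radius comparable to $2^j$.
\end{definition}

The constants $C$ and $C_A$ are uniform in all dyadic indices. They may grow in each of the finitely many steps below. The following rules come from Young's and Bernstein's inequalities and from the submultiplicativity of the weight.
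\begin{itemize}
\item[(P1)] Scale $m$ implies scale $m'$ for $m'\le m+C$, with the same size. Sizes multiply under pointwise products. A multiplier of order $s$, localised smoothly at frequency $2^j$ with $j\ge m-C$, multiplies the size by $2^{sj}$.
\item[(P2)] Let $F$ and the $H_l$ have scale $m$, with sizes $L$ and $L'2^{\alpha l}$. Then $DF[(H_l)_l]$ has scale $m$ and size $LL'$. If $L$ is a strong size and $H_l=0$ for $l<m'-C$, the size is $LL'4^{-m'}$.
\item[(P3)] We have $\|S_{l+C}y_l\|_\infty\les2^{\alpha l}\|y\|$. Hence a polynomial of size $L$ is bounded in $L^\infty$ by $C_RL$ on $\Yy_R$. The same holds for its derivatives, in directions of norm one in $\Yy$ or of the form $\bPi f$ with $\|f\|_{C^{-\alpha}}\le1$.
\end{itemize}

A \emph{noise polynomial} is defined in the same way, but each monomial has one further argument $e(x-\zeta_0)$, where $e\in L^2(\T;\R^3)$. This argument carries no weight and no spectral condition. We do not integrate over $\zeta_0$ in the size, which thus becomes a function $\mathsf k(\zeta_0)$.

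\subsection{Four classes of fields}
\begin{definition}
Let $\nu\ge0$.
\begin{itemize}
\item $\Zz^\nu$ consists of the fields $X=\Le\dv\sum_{k\ge0}G_k$, where $G_k$ has no constant term and has scale $k$, frequency $\les2^k$ and strong size $2^{(1+\alpha-\nu)k}$. In particular $G_k$ has size $2^{-(\delta+\nu)k}$.
\item $\Hh^\nu$ consists of the sums $H=\sum_{m\le j}H_{j,m}$, where $H_{j,m}$ is divergence free and has frequency $\asymp2^j$, scale $m$ and size $2^{\alpha j+(2-\nu)m}$.
\item $\Rr^\nu$ consists of the fields $H+\Le\dv\sum_mF_m$, where $H\in\Hh^\nu$ and $F_m$ has scale $m$, frequency $\les2^m$ and size $2^{(1+\alpha-\nu)m}$.
\item $\Nn^\nu$ consists of the sums $M=\sum_{m\le j}M_{j,m}$ of divergence-free noise polynomials of frequency $\asymp2^j$ and scale $m$ such that
\[
\|\mathsf k\|_1+2^{-3m}\|\mathsf k\|_\infty\les2^{\alpha j-(\frac12+\nu)m}.
\]
\end{itemize}
\end{definition}

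The basic examples are $\sigma=\sum_j\Pi_j\sigma\in\Nn^\eta$ and
\[
X^0(y)=\sum_l\Le\tilde\Pi_ly_l\in\Zz^0,\qquad\text{with } G_l=\nabla\Delta^{-1}\tilde\Pi_ly_l .
\]
We have $X^0(\bPi f)=f$ for velocity fields $f$, and $X^0(\Aa y)=\Delta X^0(y)$. Inserting $1=S_m+\sum_{j>m}\Pi_j$ gives one more rule.
\begin{itemize}
\item[(P4)] If $F_{k,m}$ has scale $m$, frequency $\les2^k$ and size $2^{(2-\nu)m-\delta k}$, then $\Le\dv\sum_{m\le k}F_{k,m}\in\Rr^\nu$.
\end{itemize}

For a noise polynomial $M$, let $|M(x)|$ be the norm of $e\mapsto(Me)(x)$ on $L^2$. Summing over $m$, and using $\|\mathsf k\|_2^2\le\|\mathsf k\|_1\|\mathsf k\|_\infty$, we find on $\Yy_R$ that
\begin{equation}\label{tame}
\|\Pi_lH\|_\infty\les2^{(\alpha+2-\eta)l},\qquad \sup_x|\Pi_lM(x)|\les2^{(\alpha+1-\eta)l}
\end{equation}
for $H\in\Hh^\eta$ and $M\in\Nn^\eta$. Such an $M$ also maps $L^\infty$ boundedly to $C^{-\alpha}$. If $\nu>3$, then elements of $\Rr^\nu$ are bounded in $C^{-\alpha}$, and elements of $\Nn^\nu$ map $L^1$ boundedly to $C^{-\alpha}$. The Lipschitz constants in $y$ satisfy the same bounds.

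\subsection{Operations}
We need two commutator identities. Let $h$ be divergence free. By translation invariance, a polynomial $G$ satisfies
\begin{equation}\label{com1}
DG[h\cdot\nabla y]=h\cdot\nabla G+\Gamma(G,h),
\end{equation}
where
\[
\Gamma(G,h)(x)=\sum_{\rm monomials}\sum_i\int\big(h(x-\zeta_i)-h(x)\big)\cdot\nabla_{\zeta_i}K(\zeta)\,[\,\cdots]\,d\zeta .
\]
Next, let $K_j$ be the kernel of $\Pi_j\Le\dv$. Then
\begin{equation}\label{com2}
\begin{gathered}
K_j*(h\cdot\nabla G)-h\cdot\nabla(K_j*G)=\dv B_j(G,h),\\
B_j(G,h)(x)=\int\big(h(x-\zeta)-h(x)\big)\otimes K_j(\zeta)G(x-\zeta)\,d\zeta .
\end{gathered}
\end{equation}
Finally, we define
\[
\Tt(X',X)=DX\big[(\rho S_lX'\cdot\nabla y_l)_l\big]-\Le(\rho X'\cdot\nabla X).
\]
Traces are sums over an orthonormal basis of $L^2$.

\begin{lemma}\label{l:ops}
Let $X\in\Zz^\nu$.
\begin{enumerate}
\item[(a)] $\Pi_jX$ has scale $j$ and size $2^{(\alpha-\nu)j}$. Hence $\Delta X\in\Hh^\nu$.
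\item[(b)] If $H\in\Hh^{\nu'}$ with $\nu'>0$, then $DX[\bPi H]\in\Rr^{\nu+\nu'}$.
\item[(c)] If $M\in\Nn^{\nu'}$ and $M'\in\Nn^{\nu''}$ with $\nu',\nu''>0$, then
\[
DX[\bPi M]\in\Nn^{\nu+\nu'},\qquad \tr D^2X[\bPi M,\bPi M']\in\Rr^{\nu+\nu'+\nu''}.
\]
If instead $M$ maps $L^1$ and $M'$ maps $L^\infty$ boundedly to $C^{-\alpha}$, the trace is bounded in $C^{-\alpha}$.
\item[(d)] If $X'\in\Zz^{\nu'}$, then $\Tt(X',X)\in\Rr^{\nu+\nu'+\eta}$.
\item[(e)] If the $F_m$ are as in the definition of $\Rr^\nu$, there is $\bar X=\Le\dv\sum_m\bar G_m\in\Zz^\nu$ with $D\bar X[\Aa y]=\Le\dv\sum_mF_m$. Moreover $\bar G_m=0$ whenever $F_m=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) We have $\Pi_jX=\sum_{k\ge j-C}K_j*G_k$, and the $k$-th term has size $2^{j-(\delta+\nu)k}$.

(b) Put $H_m=\sum_jH_{j,m}$. Then $\Pi_lH_m$ has scale $m$ and size $2^{\alpha l+(2-\nu')m}$, and it vanishes for $l<m-C$. For $m\le k$, the polynomial $DG_k[\bPi H_m]$ has scale $m$ and size $2^{(2-\nu')m-(\delta+\nu)k}$, so (P4) applies. For $m>k$ it has scale $k$ and size $2^{-\nu'm}2^{(1+\alpha-\nu)k}$, by (P2). The sum over $m>k$ is an admissible $F_k$.

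(c) Put $M_m=\sum_jM_{j,m}$, and consider
\[
\Pi_jDX[\bPi M_m]=\sum_{k\ge j-C}K_j*DG_k[\bPi M_m].
\]
Its size function is dominated by a sum of convolutions of the size functions of $2^{-\alpha l}\Pi_lM_m$ with positive measures. These measures have total mass $\les2^{(\alpha-\nu)j}$. Because of the factor $K_j$, each has a density bounded by $2^{3j}$ times the bound on its mass. For $m\le j$ we assign scale $m$ and use only the masses. For $m>j$ we assign scale $j$, obtain both norms from the $L^1$ norm for $M_m$, and sum $2^{-(\frac12+\nu')m}$ over $m>j$. This proves the first claim.

The trace integrates the product of two kernels over their common noise variable. Consider $M_m$ and $M'_{m'}$ with $m\le m'$; the other order is symmetric. We bound the integral by $\|\mathsf k\|_\infty\|\mathsf k'\|_1$. Thus two legs $l,l'\ge m-C$ are replaced by a polynomial of scale $m$, and the size is multiplied by
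\[
2^{3m}2^{-(\frac12+\nu')m}2^{-(\frac12+\nu'')m'} .
\]
The sum over $m'\ge m$ is $\les2^{(2-\nu'-\nu'')m}$, and we conclude as in (b). For the last claim, the same $L^\infty$--$L^1$ pairing gives
\[
\Big|\sum_e(\Pi_lMe)(x)\otimes(\Pi_{l'}M'e)(x')\Big|\les2^{\alpha(l+l')}.
\]
Hence the trace of $D^2G_k$ is bounded by $2^{-\delta k}$ in $L^\infty$, which suffices.

(d) Let $h_m=\rho\Pi_mX'$. By (a) it has scale $m$ and size $2^{(\alpha-\nu')m}$. It has frequency $\asymp2^m$, so an increment of $h_m$ over a distance $|\zeta|$ has size
\[
L_m|\zeta|(1+2^m|\zeta|)^A,\qquad L_m=2^{(2-\eta-\nu')m}.
\]
The field $\Tt(X',X)$ is the sum over $m$ of
\[
\Le\dv\sum_kDG_k\big[(\mathbf 1_{l\ge m}h_m\cdot\nabla y_l)_l\big]-\Le(h_m\cdot\nabla X).
\]
Choose $C_1$ such that all legs of $G_k$ are at least $m$ when $k\ge m+C_1$.

Suppose first that $k<m+C_1$. We move the derivative from $y_l$ to the kernel, which costs a factor $2^l$. Since $l\ge m$, the strong size shows that the $k$-th term has scale $k$ and size $L_m4^{-m}2^{(1+\alpha-\nu)k}$. The sum over $m>k-C_1$ is an admissible $F_k$.

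For $k\ge m+C_1$ we use \eqref{com1}. The gradient costs $2^{l_i}\les4^{l_i}2^{-k}$, and the increment costs $L_m2^{-k}$. Hence $\Gamma(G_k,h_m)$ has scale $m$, frequency $\les2^k$ and size $L_m2^{-(\delta+\nu)k}$, so (P4) applies.

It remains to treat
\[
\Le\dv\sum_{k\ge m+C_1}h_m\cdot\nabla G_k-\Le(h_m\cdot\nabla X).
\]
We insert $1=S_{m+C_2}+\sum_{j>m+C_2}\Pi_j$ in front of the first term and in front of $X$. If $C_2$ is large, only $k\ge j-C\ge m+C_1$ contributes to the block $j>m+C_2$ in either term. By \eqref{com2} this block equals $\Le\dv\sum_kB_j(G_k,h_m)$. It has frequency $\asymp2^j$, scale $m$ and size $L_m2^{(\alpha-\nu)j}$, so it is an admissible $H_{j,m}$. Three terms are left.
\begin{itemize}
\item The stress $S_{m+C_2}\sum_k\dv(h_m\otimes G_k)$ has size $L_m2^{-(\delta+\nu)m}$. It is an admissible $F_m$.
\item For $m-3\le j\le m+C_2$, the stress $h_m\otimes\Pi_jX$ has size $2^{(2\alpha-\nu-\nu')m}$. It is an admissible $F_m$, since $2\alpha\le1+\alpha-\eta$.
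\item For $j<m-3$, the field $\Le(h_m\cdot\nabla\Pi_jX)$ has frequency $\asymp2^m$, scale $j$ and size $2^{(\alpha-\nu')m}2^{(1+\alpha-\nu)j}$. It is an admissible $H_{m,j}$.
\end{itemize}

(e) The divergence annihilates the constant term of $F_m$, so we discard it. Set
\[
\bar G_m(y)=-\int_0^\infty F_m(e^{t\Aa}y)\,dt,
\]
so that $D\bar G_m[\Aa y]=F_m$. The symbol of $-\Aa_l$ is smooth at scale $2^l$ and bounded below by $c4^l$. For $l\ge m-C$, the kernel of $S_{l+C}e^{t\Aa_l}$ therefore has $L^1$ norm $\les e^{-c4^lt}$ against the weight $(1+2^m|\zeta|)^A$. The time integral gains $4^{-\max_il_i}$, which turns the size of $F_m$ into the strong size of $\bar G_m$.
\end{proof}

\section{From polynomials to a normal form}\label{s:nf}

Given a field $Z(y)$, we write $b_l=\rho S_lZ(y)$ and $b\cdot\nabla y=(b_l\cdot\nabla y_l)_l$.

\begin{proposition}\label{pr:nf}
For every $R>0$ there are maps $Z,N,M$ on $\Yy_R$ with the following properties.
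\begin{enumerate}
\item[(i)] $Z=X^0+g$, where $g\in\Zz^\eta$ has finitely many scales and its constants do not depend on $R$. The map $g:\Yy_R\to\Bb$ has Lipschitz constant at most $\frac12$.
\item[(ii)] $N$ is an element of $\Hh^\eta$ plus a term bounded in $C^{-\alpha}$. $M$ is an element of $\Nn^\eta$ plus an operator bounded from $L^1$ to $C^{-\alpha}$. Both satisfy \eqref{tame}, and so do their Lipschitz constants.
\item[(iii)] $DZ[\bPi M]=\sigma$ and
\[
DZ\big[\Aa y-b\cdot\nabla y+\bPi N\big]+\tfrac12\tr D^2Z[\bPi M,\bPi M]=\Delta Z-\Le(\rho Z\cdot\nabla Z).
\]
\end{enumerate}
\end{proposition}

\begin{proof}
Write $\Dd f=Dg[\bPi f]$. The identities in (iii) are equivalent to
\begin{equation}\label{goal}
\begin{gathered}
(1+\Dd)M=\sigma,\\
(1+\Dd)N=\Delta g-Dg[\Aa y]+\Tt(Z,Z)-\tfrac12\tr D^2g[\bPi M,\bPi M].
\end{gathered}
\end{equation}
Fix an integer $J>3/\eta$, and a further integer $k_0$ to be chosen below. Starting from $X^0$ and $M^0=\sigma$, we construct
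\[
X^i\in\Zz^{i\eta},\qquad N^i\in\Hh^{i\eta},\qquad M^i\in\Nn^{(i+1)\eta},\qquad 1\le i\le J .
\]
Given the terms of lower order, set
\begin{align*}
Y^i={}&\sum_{i_1+i_2=i-1}\Tt(X^{i_1},X^{i_2})-\sum_{\substack{i_1+i_2=i\\ i_1,i_2\ge1}}DX^{i_1}[\bPi N^{i_2}]\\
&-\frac12\sum_{\substack{i_1+i_2+i_3=i-1\\ i_1\ge1}}\tr D^2X^{i_1}[\bPi M^{i_2},\bPi M^{i_3}].
\end{align*}
By Lemma~\ref{l:ops} we have $Y^i=H^i+\Le\dv\sum_mF^i_m\in\Rr^{i\eta}$. Let $X^i$ be given by part (e) of that lemma, applied to the $F^i_m$ with $m\ge k_0$, and set
\[
N^i=\Delta X^i+H^i,\qquad M^i=-\sum_{\substack{i_1+i_2=i\\ i_1\ge1}}DX^{i_1}[\bPi M^{i_2}].
\]
The constants in these classes do not depend on $k_0$. Every term of $\Tt$ has scale at most $m+C$ for some $m$ with $\rho\Pi_m\ne0$. The other terms of $Y^i$ have scale at most $k+C$, where $k$ is a scale of some $X^{i_1}$ with $i_1\ge1$. By induction, each $X^i$ with $i\ge1$ has finitely many scales.

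Let $g=X^1+\dots+X^J$. Only scales $k\ge k_0$ occur in $g$, so (P3) gives
\[
\|\Pi_jDg[y']\|_\infty\le C_R\,2^{\alpha j-\eta\max\{j,k_0\}}
\]
for the directions $y'$ listed there. We choose $k_0$ so large that (i) holds and that $\Dd$ has norm at most $\frac12$ on $C^{-\alpha}$.

Define $M=(1+\Dd)^{-1}\sigma$. Then
\[
M-\sum_{i\le J}M^i=-(1+\Dd)^{-1}\sum_{\substack{i_1+i_2>J\\ i_1\ge1}}DX^{i_1}[\bPi M^{i_2}].
\]
The last sum lies in $\Nn^\nu$ with $\nu>3$. Hence the left side maps $L^1$ boundedly to $C^{-\alpha}$.

Let $L$ be the right side of the second equation in \eqref{goal}, minus $(1+\Dd)\sum_{i\le J}N^i$. By construction, $L$ consists of terms of three kinds:
\begin{itemize}
\item the fields $\Le\dv\sum_{m<k_0}F^i_m$;
\item terms of order greater than $J$, which lie in $\Rr^\nu$ with $\nu>3$;
\item traces which contain $M-\sum_iM^i$.
\end{itemize}
All of them are bounded in $C^{-\alpha}$, the last by Lemma~\ref{l:ops}(c). Thus $N=\sum_iN^i+(1+\Dd)^{-1}L$ solves \eqref{goal}. The Lipschitz bounds follow from multilinearity and the resolvent identity.
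\end{proof}

We record three consequences. First, $Z:\Yy_R\to\Bb$ is Lipschitz, $Z(0)=0$, and
\begin{equation}\label{tail}
\|(1-S_n)Z(y)\|_\Bb\les\Big(\sum_{l\ge n-2}U_l\Big)^{1/p}+2^{-\gamma n}.
\end{equation}
Second, for $\|z_0\|_\Bb\le R/2$ the equation $w+g(\bPi w)=z_0$ can be solved by contraction. This gives
\begin{equation}\label{lift}
y_0=\bPi w,\qquad Z(y_0)=z_0,\qquad \|y_0\|\le2\|z_0\|_\Bb,
\end{equation}
and the map $z_0\mapsto y_0$ has Lipschitz constant at most $2$. Third, a leg $l\le n$ occurs only in those $G_k$ with $k\le n+C$. Therefore $DZ[(\mathbf 1_{l\le n}y'_l)_l]$ has frequency $\les2^n$, and
\begin{equation}\label{CM}
DZ\big[(\mathbf 1_{l\le n}y'_l)_l\big]=\sigma h\quad\text{for some $h$ with }\|h\|_2\les2^n\|y'\| .
\end{equation}

\section{The remainder equation}\label{s:rem}

\subsection{The auxiliary fields}
Given an adapted, spatially smooth, divergence-free field $a$ and adapted scalars $\lambda_l\ge0$, consider in $\Yy_R$ the system
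\begin{equation}\label{yeq}
dy_l=\big(\Aa_ly_l-(a+b_l)\cdot\nabla y_l+\Pi_lN(y)-\lambda_ly_l\big)dt+\Pi_lM(y)\,dW .
\end{equation}
In our applications $a$ and $\lambda$ are locally Lipschitz functions of the unknowns, and $a$ has frequency $\les1/\eps$. The operator $\Aa$ generates an analytic semigroup on the $L^p$ space $\Yy$. By \eqref{tame}, the drift loses at most $1-\frac\gamma4$ powers of $-\Aa$, and the noise at most $\frac12-\frac\gamma4$ powers. The usual fixed-point argument \cite{NVW} therefore gives a unique local solution with continuous paths, also when \eqref{yeq} is coupled to \eqref{reg}. We always start from data of the form $\bPi w$, so each $y_l$ is smooth in space.

\begin{lemma}\label{l:ito}
As long as $y$ stays in $\Yy_R$,
\begin{equation}\label{Ul}
dU_l\le\big(C4^l2^{-\gamma pl}-(c4^l+\lambda_l)U_l\big)dt+d\mathsf m_l,
\end{equation}
where the $\mathsf m_l$ are local martingales whose sum $\mathsf m$ satisfies
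\[
d\langle\mathsf m\rangle\les\Big(\sum_l4^lU_l\Big)^{1-\gamma/2}dt.
\]
Moreover $z=Z(y)$ solves
\begin{equation}\label{zeq}
dz=\big(\Delta z-\Le(\rho z\cdot\nabla z)-DZ[a\cdot\nabla y+\lambda y]\big)dt+\sigma\,dW .
\end{equation}
\end{lemma}

\begin{proof}
Apply It\^o's formula to $\|y_l\|_p^p$. The transport term vanishes, and Lemma~\ref{l:diss} gives $-c4^lU_l$. By \eqref{tame}, the drift $N$ and the It\^o correction contribute at most
\[
C4^l\big(2^{-\gamma l}U_l^{1-1/p}+4^{-\gamma l}U_l^{1-2/p}\big).
\]
Young's inequality yields \eqref{Ul}. The quadratic variation is bounded by
\[
\Big(\sum_l2^{(1-\gamma)l}U_l^{1-1/p}\Big)^2\les\sum_l(4^l)^{1-\gamma/2}U_l,
\]
and we conclude with H\"older's inequality.

Each monomial depends on finitely many Fourier coefficients, so It\^o's formula applies to it. The resulting series for $G_k$ converge absolutely, because of the strong size. Since $g$ has finitely many scales, \eqref{zeq} follows from Proposition~\ref{pr:nf}(iii).
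\end{proof}

\subsection{The stress}
Let $I(\zeta)=|\zeta|^{\delta-3}$. This kernel is integrable on $\T$.

\begin{lemma}\label{l:stress}
Let $X\in\Zz^0$ and $\|y\|\le1$, and let $a,v\in H^1$ be velocity fields. Then
\[
DX[a\cdot\nabla y]-\Le(a\cdot\nabla X)=\Le\dv f_1,\qquad \rho X\cdot\nabla v=\dv f_2,
\]
where
\[
|f_1|^2\les\|y\|^2\,I*|\nabla a|^2,\qquad |f_2|^2\les\|y\|^2\,I*|\nabla v|^2 .
\]
\end{lemma}

\begin{proof}
Let $I_j(\zeta)=2^j|\zeta|^{-2}(1+2^j|\zeta|)^{-2}$, so that $\sum_j2^{-\delta j}I_j\les I$. By the Cauchy--Schwarz inequality, it suffices to write each stress as a sum over $j$ of terms whose squares are bounded by $\|y\|^24^{-\delta j}I_j*|\nabla a|^2$, or by the same expression with $v$. We use
\begin{equation}\label{seg}
|a(x-\zeta)-a(x)|^2\le|\zeta|^2\int_0^1|\nabla a(x-s\zeta)|^2ds .
\end{equation}
If we integrate this against $4^j2^{3j}(1+2^j|\zeta|)^{-A}d\zeta$ with $A$ large, the result is $\les I_j*|\nabla a|^2$.

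Since $G_k=S_{k+C}G_k$, the identities \eqref{com1} and \eqref{com2} show that we may take
\[
f_1=\sum_kS_{k+C}\Gamma(G_k,a)+\sum_j\sum_{k\ge j-C}B_j(G_k,a).
\]
We have $\sum_{k\ge j-C}\|G_k\|_\infty\les2^{-\delta j}\|y\|$. The bound on the $B_j$ thus follows from \eqref{seg}.

In $\Gamma(G_k,a)$, consider the differentiated leg $l=l_i$. We write $\nabla_{\zeta_i}K$ as the convolution of $K$ with the gradient of the kernel of $S_{l+C}$. The modulus of that gradient is $2^l\omega_l$, where $\omega_l$ is bounded by $C2^{3l}$ and decays rapidly at scale $2^{-l}$. H\"older's inequality gives
\[
\int\omega_l\,|a(\cdot)-a(x)|\,|y_l|\les2^{3l/p}\|y_l\|_p\Big(\int\omega_l\,|a(\cdot)-a(x)|^2\Big)^{1/2}
\]
for any translate of $\omega_l$. The other legs are bounded by (P3). Using $2^l\les4^l2^{-k}$ and the strong size, we obtain
\[
|\Gamma(G_k,a)(x)|^2\les\|y\|^24^{-\delta k}\int4^k|a(x-\zeta)-a(x)|^2\,\mathsf n_k(d\zeta),
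\]
where $\mathsf n_k$ is a positive measure with $\int(1+2^k|\zeta|)^A\,d\mathsf n_k\les1$ for all $A$. We apply \eqref{seg} and then convolve with the kernel of $S_{k+C}$. This produces a density bounded by $CI_k$, as required.

Finally, let $h_j=\rho\Pi_jX$, so that $\|h_j\|_\infty\les2^{\alpha j}\|y\|$. The field $h_j\cdot\nabla S_{j-3}v$ has frequency $\asymp2^j$. We take
\[
f_2=\sum_j\Big(h_j\otimes(v-S_{j-3}v)+\nabla\Delta^{-1}(h_j\cdot\nabla S_{j-3}v)\Big).
\]
The first term is bounded by \eqref{seg}. In the second, the multiplier gains $2^{-j}$ and has a rapidly decaying kernel at scale $2^{-j}$.
\end{proof}

\subsection{Large scales}
We use the normal form with $R=1$, and a small radius $R_0$ which is fixed in the next proof. Define
\begin{gather*}
V(u)=\inf\big\{\|u-z\|_2^2:\ \|z\|_\Bb\le R_0/4\big\},\\
|u|_*=\sup_{n\ge-1}2^{\gamma n/2}\|(1-S_n)u\|_\Bb .
\end{gather*}
The function $V$ is convex and locally bounded on $\Bb$, hence continuous. The sets $\{|u|_*\le L\}$ are compact in $\Bb$.

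\begin{proposition}\label{pr:energy}
The solution of \eqref{reg} is global. It can be written as $u^\eps=v+Z(y)$, where $\|y\|<R_0$, $\|Z(y)\|_{C^{-\alpha}}\le1$ and $\|v(0)\|_2^2\le V(u_0)+1$. The remainder solves
\begin{equation}\label{veq}
\partial_tv+\Le(\rho v\cdot\nabla v)=\Delta v+\Le\dv f,
\end{equation}
where
\begin{equation}\label{fbound}
|f|^2\les\|y\|^2\big(I*|\nabla v|^2+\mu^2\big).
\end{equation}
Here $\mu$ is a scalar process with $\sup_t\E\mu(t)^\ell<\infty$ for all $\ell$, uniformly in $\eps$ and $u_0$. Furthermore,
\begin{align}
&\tfrac{d}{dt}\|v\|_2^2+\tfrac12\|\nabla v\|_2^2\les\mu^2\|y\|^2,\label{energy}\\
&P^\eps_tV\le Ce^{-t/2}V+C\qquad(t\ge1),\label{lyap}\\
&\E\int_t^{t+1}|u^\eps(s)|_*\,ds\le C_t\big(1+V(u_0)\big)\qquad(t>0).\label{comp}
\end{align}
\end{proposition}

\begin{proof}
Choose $z_0$ with $\|z_0\|_\Bb\le R_0/4$ and $\|u_0-z_0\|_2^2\le V(u_0)+1$, and lift it by \eqref{lift}. We solve \eqref{reg} together with \eqref{yeq}, where
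\[
v=u-Z(y),\qquad a=\rho v,\qquad \omega=1-U/R_0^p,\qquad \lambda_l=\mu=\omega^{-1-2/\gamma}.
\]

\emph{The barrier.} Let $\mathcal E=\sum_l4^lU_l$ and $\ell\ge1$. By Lemma~\ref{l:ito}, the drift of $\omega^{-\ell}$ is at most
\[
\ell R_0^{-p}\omega^{-\ell-1}\big(C-c\mathcal E-\mu U+C_\ell\,\omega^{-1}\mathcal E^{1-\gamma/2}\big).
\]
Young's inequality bounds the bracket by $C_\ell\omega^{-2/\gamma}-\mu U=\mu(C_\ell\omega-U)$. As $\omega\to0$ we have $U\to R_0^p$, so the drift is at most $C_\ell-\omega^{-\ell}$. Hence $\omega$ never vanishes, and all moments of $\mu$ are bounded.

\emph{The remainder.} Subtracting \eqref{zeq} from \eqref{reg} gives
\[
\partial_tv+\Le(a\cdot\nabla v)-\Delta v=\big(DZ[a\cdot\nabla y]-\Le(a\cdot\nabla z)\big)-\Le(\rho z\cdot\nabla v)+\mu DZ[y].
\]
For fixed $\eps$ this is a parabolic equation for $v$ with the smooth drift $\rho u$ and a force in $L^2_tH^{-1}$. Thus $v\in C_tL^2\cap L^2_tH^1$. The last term is $\Le\dv$ of a stress bounded by $C\mu\|y\|$. The others are covered by Lemma~\ref{l:stress}. The kernel of $\rho$ is a rapidly decaying approximate identity, so $I*|\nabla a|^2\les I*|\nabla v|^2$. This proves \eqref{veq} and \eqref{fbound}.

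Testing with $v$ gives
\[
\tfrac{d}{dt}\|v\|_2^2+\|\nabla v\|_2^2\le\|f\|_2^2\le CR_0^2\|\nabla v\|_2^2+C\mu^2\|y\|^2,
\]
with $C$ independent of $R_0$. We fix $R_0$ so small that $CR_0^2\le\frac12$ and $\|Z\|_{C^{-\alpha}}\le1$ on $\Yy_{R_0}$. This gives \eqref{energy} and global existence.

\emph{Smoothing.} By \eqref{Ul} we have $\E U_l(t)\les e^{-c4^lt}+2^{-\gamma pl}$. Set
\[
\Lambda^p=1+\sum_l2^{\gamma pl/2}U_l .
\]
Then $\E\Lambda(t)^p$ is bounded on $[t_0,\infty)$ for every $t_0>0$. By \eqref{tail} we have $|z|_*\les\Lambda$. Since $H^1\subset C^{-1/2}$ and $\beta-\frac12\ge\gamma$, we also have $|v|_*\les\|\nabla v\|_2$. This gives \eqref{comp}.

Finally, choose $n$ with $2^{\gamma n/2}\asymp\Lambda$ such that $\|(1-S_n)z\|_\Bb\le R_0/4$. Then
\[
V(u)\le2\|v\|_2^2+2\|S_nz\|_2^2\les\|v\|_2^2+\Lambda^{4/\gamma}.
\]
As $4/\gamma\le p$, the bound \eqref{lyap} follows from \eqref{energy} and Poincar\'e's inequality.
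\end{proof}

\section{Main result}\label{s:main}

\subsection{Statement of main theorems}
We interpret the non-linearity as a limit of mollified products, as is done for energy solutions \cite{GoJ,GJ}. A \emph{test field} is a divergence-free trigonometric polynomial of mean zero.

\begin{definition}
A \emph{weak solution} of \eqref{NS} is an adapted process $u$ with continuous paths in $H^{-1}$, on a filtered probability space carrying a cylindrical Wiener process $W$, such that for every test field $\varphi$
\[
\langle u(t)-u_0,\varphi\rangle=\int_0^t\langle u,\Delta\varphi\rangle ds+\lim_{n\to\infty}\int_0^t\langle S_nu\otimes S_nu,\nabla\varphi\rangle ds+\langle W(t),\sigma\varphi\rangle .
\]
The limit is in probability, locally uniformly in $t$.

A point of $(0,\infty)\times\T$ is \emph{regular} for a path $u$ if $\sup_t\|\psi u(t)\|_{C^{-\alpha}}<\infty$ for some smooth $\psi$ which does not vanish at that point. The other points form the \emph{singular set}.
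\end{definition}

\begin{theorem}\label{th:erg}
Every sequence $\eps\to0$ has a subsequence along which, for all $u_0\in\Bb$, the law of $u^\eps$ converges weakly on $C(\R_+;H^{-1})$. The limits have the following properties.
\begin{enumerate}
\item Each is the law of a weak solution of \eqref{NS}.
\item For every $t$ we have $u(t)\in\Bb$ almost surely, and $u$ is a Markov process with transition kernels $P_t$ on $\Bb$. For $t>0$, the map $u_0\mapsto P_t(u_0,\cdot)$ is continuous in total variation.
\item The semigroup $P_t$ has a unique invariant probability measure $\varpi$, and
\[
\|P_t(u_0,\cdot)-\varpi\|_\TV\le Ce^{-ct}\big(1+V(u_0)\big).
\]
\end{enumerate}
\end{theorem}

\begin{theorem}\label{th:ckn}
Under any limit point of the laws of $u^\eps$, the following holds almost surely. On every bounded time interval,
\[
u\in\big(L^\infty_tL^2\cap L^2_tH^1\big)+L^\infty_tC^{-\alpha},
\]
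and the singular set has one-dimensional parabolic Hausdorff measure zero. In particular, the set of singular times has $\frac12$-dimensional Hausdorff measure zero.
\end{theorem}

The exponent $\alpha$ can be taken arbitrarily close to $\kappa$. Even the solution of the linear equation does not belong to $C^{-\kappa}$.

\subsection{Proof of Theorem~\ref{th:erg}}
We use four lemmas, all uniform in $\eps$.

\begin{lemma}\label{l:tight}
For $u_0\in\Bb$, the laws of $u^\eps$ are tight on $C(\R_+;H^{-1})$. Every limit point as $\eps\to0$ is the law of a weak solution.
\end{lemma}

\begin{lemma}\label{l:couple}
For all $L,t_0,\iota>0$ there is $\iota'>0$ such that
\[
\|P^\eps_t(u_0,\cdot)-P^\eps_t(u_0',\cdot)\|_\TV\le\iota
\]
whenever $t\ge t_0$, $\|u_0\|_\Bb,\|u_0'\|_\Bb\le L$ and $\|u_0-u_0'\|_\Bb\le\iota'$.
\end{lemma}

\begin{lemma}\label{l:fixed}
Let $u_0\in\Bb$ and $t_0>0$. The maps $t\mapsto P^\eps_t(u_0,\cdot)$ are uniformly equicontinuous in total variation on $[t_0,\infty)$. For every $t>0$, the measures $P_t^\eps(u_0,\cdot)$ are tight on $\Bb$.
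\end{lemma}

\begin{lemma}\label{l:small}
For every $L$ there are $T_0,\iota>0$ such that
\[
\|P^\eps_T(u_0,\cdot)-P^\eps_T(u_0',\cdot)\|_\TV\le1-\iota
\]
whenever $T\ge T_0$ and $V(u_0)+V(u_0')\le L$.
\end{lemma}

We also use Harris' theorem in the following form \cite{HM,HaiN}. Suppose that a Markov kernel $P$ satisfies $PV\le\frac12V+b$, and that $\|P(x,\cdot)-P(x',\cdot)\|_\TV\le1-\iota$ whenever $V(x)+V(x')\le8b$. Then $P$ has a unique invariant probability measure, and $P^n(x,\cdot)$ is within $Ce^{-cn}(1+V(x))$ of it in total variation. The constants depend only on $b$ and $\iota$.

By \eqref{lyap} and Lemma~\ref{l:small}, this applies to $P^\eps_T$ for one large $T$. By uniqueness, the invariant measure of $P^\eps_T$ is invariant under every $P^\eps_t$. Hence
\begin{equation}\label{mix}
\|P^\eps_t(u_0,\cdot)-P^\eps_{t'}(u_0',\cdot)\|_\TV\le Ce^{-ct}\big(1+V(u_0)\big)+Ce^{-ct'}\big(1+V(u_0')\big).
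\end{equation}

By Lemma~\ref{l:fixed} and a diagonal argument, there is a subsequence along which $P^\eps_t(u_0,\cdot)$ converges weakly on $\Bb$ for rational $t>0$ and for $u_0$ in a countable dense set. The equicontinuity in Lemmas~\ref{l:couple} and~\ref{l:fixed} extends this convergence to all $t>0$ and $u_0\in\Bb$. Call the limit $P_t(u_0,\cdot)$. Total variation is weakly lower semicontinuous, so $P_t$ inherits Lemma~\ref{l:couple} and \eqref{mix}.

Suppose that $\Phi^\eps$ are uniformly bounded functions which converge to a continuous $\Phi$, uniformly on compact subsets of $\Bb$. By tightness, $P^\eps_t\Phi^\eps\to P_t\Phi$ pointwise. By Lemma~\ref{l:couple}, this convergence is again uniform on compact sets. Iterating, we obtain the Chapman--Kolmogorov equation for $P_t$. We also see that the finite-dimensional distributions of $u^\eps$ converge to those of the Markov process with kernels $P_t$. Together with Lemma~\ref{l:tight}, this proves the convergence of the laws and claims (1) and (2).

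By \eqref{mix}, $P_t(u_0,\cdot)$ is Cauchy in total variation as $t\to\infty$, and its limit $\varpi$ does not depend on $u_0$. This limit is invariant and is the only invariant probability measure. Letting $t'\to\infty$ in \eqref{mix} gives (3). \qed

\subsection{Proof of Theorem~\ref{th:ckn}}
Fix $T$ and $L$. Let $\mathcal S^\eps$ be the set of paths $u=v+z$ on $[0,T]$ such that $\|z\|_{C^{-\alpha}}\le1$, the field $v$ solves \eqref{veq} with $|f|^2\le C(I*|\nabla v|^2+\mu^2)$, and
\[
\sup_t\|v\|_2^2+\int_0^T\big(\|\nabla v\|_2^2+\mu^2\big)dt\le L .
\]
By Proposition~\ref{pr:energy}, $u^\eps\in\mathcal S^\eps$ on an event of probability at least $1-C/L$, where $C$ depends on $T$ and $u_0$. By the Portmanteau theorem, a limit law gives mass at least $1-C/L$ to the closed set
\[
\bigcap_n\overline{\bigcup_{\eps<1/n}\mathcal S^\eps}.
\]
It therefore suffices to prove the claims for a deterministic limit $u$ of paths $v^\eps+z^\eps\in\mathcal S^\eps$ with $\eps\to0$.

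Let $\pi^\eps$ be the pressure in \eqref{veq}, so that $-\Delta\pi^\eps=\dv\dv(\rho v^\eps\otimes v^\eps-f^\eps)$. It is bounded in $L^2_tL^{3/2}$, and $\partial_tv^\eps$ is bounded in $L^{4/3}_tH^{-1}$. By the Aubin--Lions lemma, along a subsequence $v^\eps\to v$ strongly in $L^2_tL^3\cap L^3_tL^3$. We may assume that $\pi^\eps\rightharpoonup\pi$ and $f^\eps\rightharpoonup f$, and that
\[
|\nabla v^\eps|^2\rightharpoonup\fm,\qquad |f^\eps|^2\rightharpoonup\ff,\qquad (\mu^\eps)^2\rightharpoonup\mathfrak u
\]
as finite measures, the last in time only. Then $v\in L^\infty_tL^2\cap L^2_tH^1$ and $\|u-v\|_{C^{-\alpha}}\le1$. With the convolution taken in space,
\begin{equation}\label{limit}
\begin{gathered}
|\nabla v|^2\le\fm,\qquad |f|^2\le\ff\les I*\fm+\mathfrak u\otimes dx,\\
-\Delta\pi=\dv\dv(v\otimes v-f).
\end{gathered}
\end{equation}
Let $\phi\ge0$ be smooth and vanish near $t=0$. We test \eqref{veq} with $2\phi v^\eps$, use $2|f^\eps||\nabla v^\eps|\le|f^\eps|^2+|\nabla v^\eps|^2$, and pass to the limit. For almost every $t$, with space-time integrals taken over $(0,t)\times\T$, we obtain
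\begin{equation}\label{lei}
\begin{split}
\int\phi|v|^2(t)+\iint\phi\,d\fm\le{}&\iint|v|^2(\partial_t+\Delta)\phi+(|v|^2+2\pi)\,v\cdot\nabla\phi\\
&+2\iint|f||v||\nabla\phi|+\iint\phi\,d\ff .
\end{split}
\end{equation}

Now Lemma~\ref{l:eps} applies. Near any point which satisfies \eqref{crit}, it gives
\[
r^{-3}\int_{B_r(x)}|v(t)|\les r^{\delta-1}=r^{-\alpha}.
\]
Hence $\psi v$, and so $\psi u$, is bounded in $C^{-\alpha}$ for a suitable cut-off $\psi$. This holds for almost every time, and then for every time because $u$ is continuous in $H^{-1}$.

The singular set is thus contained in the set where \eqref{crit} fails. Since $|\nabla v|^2$ is integrable, this set has one-dimensional parabolic Hausdorff measure zero, by the covering argument of \cite[Section~6]{CKN}. A cylinder of radius $r$ projects to a time interval of length $2r^2$, which gives the last claim. \qed

\section{Proof of the intermediate results}\label{s:proofs}

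\subsection{Proof of Lemma~\ref{l:tight}}
We use the decomposition of Proposition~\ref{pr:energy}. Constants may depend on $T$, $u_0$ and the test field $\varphi$.

\emph{Step 1.} Let $\nu>0$, and let $Y\in\Rr^\nu$ have finitely many scales. We claim that
\begin{equation}\label{trick}
\E\sup_{t\le T}\Big|\int_0^t\langle Y(y),\varphi\rangle ds\Big|\les1,
\end{equation}
with a bound that is linear in the constants of $Y$. This is clear for $\nu>3$, so we argue by downward induction in steps of $\eta$.

The part of $Y$ in $\Hh^\nu$ is bounded when paired with $\varphi$, because only finitely many frequencies contribute. By Lemma~\ref{l:ops}(e), the other part is $DX[\Aa y]$ for some $X\in\Zz^\nu$. We apply It\^o's formula to the bounded process $\langle X(y),\varphi\rangle$. Its martingale part has bounded quadratic variation per unit time, by Lemma~\ref{l:ops}(c) and Proposition~\ref{pr:nf}(ii). Apart from $DX[\Aa y]$, the drift contains the following terms.
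\begin{itemize}
\item $DX[\bPi N]$ and the trace. Each is an element of $\Rr^{\nu+\eta}$ plus a bounded term.
\item $DX[b\cdot\nabla y]=\Tt(Z,X)+\Le\dv(\rho Z\otimes X)$. The first term lies in $\Rr^{\nu+\eta}$. So does the part of the second that comes from $\rho\Pi_mZ\otimes\Pi_{m'}X$ with $|m-m'|\le3$. Only finitely many other pairs $(m,m')$ are seen by $\varphi$.
\item $DX[a\cdot\nabla y]$ and $\mu DX[y]$. By Lemma~\ref{l:stress}, their pairings with $\varphi$ are $\les\|\nabla v\|_2+\mu$.
\end{itemize}
The induction hypothesis and \eqref{energy} give \eqref{trick}.

\emph{Step 2.} We show that
\begin{equation}\label{cut}
\E\sup_{t\le T}\Big|\int_0^t\langle\rho u\otimes u-S_n\rho u\otimes S_nu,\nabla\varphi\rangle ds\Big|\les2^{-\eta n/2}.
\end{equation}
For large $n$, only pairs of blocks with $|m-m'|\le3$ and $m\ge n-C$ contribute. Insert $u=v+z$. The terms quadratic in $v$ are $\les4^{-n}\|\nabla v\|_2^2$, and the mixed terms are $\les2^{-\delta n}\|\nabla v\|_2$. In the terms quadratic in $z$, the pair $(m,m')$ gives a stress of scale $m$, frequency $\les2^m$ and size
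\[
2^{2\alpha m}\les2^{-\eta n/2}\,2^{(1+\alpha-\eta/2)m}.
\]
So \eqref{trick} applies with $\nu=\eta/2$, and \eqref{cut} follows.

\emph{Step 3.} By \eqref{energy}, $\E\sup_{t\le T}\|u^\eps\|_{H^{-s}}^2$ is bounded for $s\in(\alpha,1)$. Replace the non-linearity in the equation for $\langle u^\eps,\varphi\rangle$ by $S_n\rho u\otimes S_nu$. For fixed $n$, the resulting processes are tight in $C[0,T]$. By \eqref{cut} they approximate $\langle u^\eps,\varphi\rangle$ uniformly in $\eps$. Hence $u^\eps$ is tight in $C([0,T];H^{-1})$.

Take a limit point of the joint laws of $(u^\eps,W)$. Increments of $W$ remain independent of the past of $(u,W)$. For small $\eps$ we have $S_n\rho=S_n$, so the error in \eqref{cut} is a continuous functional of $(u^\eps,W)$ which does not depend on $\eps$. By Fatou's lemma it satisfies the same bound in the limit. This is the weak formulation. \qed

\subsection{Proof of Lemma~\ref{l:couple}}
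We use the normal form with a large radius $R\ge8L$. Lift $u_0$ and $u_0'$ to $y_0$ and $y_0'$ by \eqref{lift}. Let $y$ solve \eqref{yeq} with $a=0$ and $\lambda=0$. By \eqref{zeq}, $Z(y)$ solves \eqref{reg}. Since $\sum_l4^l2^{-\gamma pl}<\infty$, the bound \eqref{Ul} and optional stopping give
\begin{equation}\label{exit}
\mathbb P\Big(\sup_{t\le s}\|y(t)\|\ge R/2\Big)\le\big((2L)^p+C_Rs\big)(R/2)^{-p}.
\end{equation}
We fix $R$, and then $s\le t_0$, so that this is at most $\iota/3$.

For a large integer $n_0$, put $s_{n_0}=0$ and $s_{n+1}=s_n+2^{-n}$. Let $s_\infty=2^{1-n_0}\le s$ be the limit of these times. Let $y'$ solve the same equation as $y$, started from $y_0'$, with the additional drift
\[
-4^n\mathbf 1_{l\le n}(y_l'-y_l)\qquad\text{on }[s_n,s_{n+1}).
\]
Put $\mathsf d=\|y'-y\|$, and let $\tau$ be the first time at which $\|y\|$ or $\mathsf d$ reaches $R/2$.

We estimate $y'-y$ as in Lemma~\ref{l:ito}. Let $\bar U_l$ be the quantity $U_l$ for this difference. The Lipschitz bounds on $N$ and $M$ give the terms
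\[
C4^l\big(2^{-\gamma l}\mathsf d\,\bar U_l^{1-1/p}+4^{-\gamma l}\mathsf d^2\,\bar U_l^{1-2/p}\big).
\]
The only new term is $(b_l'-b_l)\cdot\nabla y_l$, where $\|b_l'-b_l\|_\infty\les2^{\alpha l}\mathsf d$. We integrate by parts and absorb the gradient using Lemma~\ref{l:diss}. This leaves $C4^{\alpha l}\mathsf d^2\bar U_l^{1-2/p}$, which is of the form above because $\alpha\le1-\gamma$. By Young's inequality, the drift of $\mathsf d^p$ on $[s_n,s_{n+1})$ is at most
\[
C_R\,\mathsf d^p-c\sum_l4^l\bar U_l-4^n\sum_{l\le n}\bar U_l\le-c'4^n\mathsf d^p,
\]
provided that $n_0$ is large. Hence $\mathsf d^p$ is a supermartingale up to $\tau$, and
\begin{equation}\label{contract}
\E\,\mathsf d(t)^p\mathbf 1_{t<\tau}\le\mathsf d(0)^p\exp\big(-c'(2^n-2^{n_0})\big),\qquad t\in[s_n,s_{n+1}).
\end{equation}

By \eqref{CM}, up to time $\tau\wedge s_\infty$ the process $Z(y')$ solves \eqref{reg} with $W$ replaced by $W'=W+\int_0^\cdot h\,dt$. Here $\|h\|_2\les8^n\mathsf d$ on $[s_n,s_{n+1})$. We set $h=0$ afterwards. By \eqref{contract},
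\[
\E\int\|h\|_2^2\,dt\le C(R,n_0)\,\mathsf d(0)^2 .
\]
By Girsanov's theorem and Pinsker's inequality, the laws of $W$ and $W'$ are within $\frac12(\E\int\|h\|_2^2\,dt)^{1/2}$ in total variation; see \cite[Appendix~A]{BKS}.

On $\{\tau\ge s_\infty\}$ we have $\mathsf d(s_n)\to0$ in probability. On this event, the solution from $u_0$ driven by $W$ therefore agrees at time $s_\infty$ with the solution from $u_0'$ driven by $W'$. Thus
\[
\|P^\eps_{s_\infty}(u_0,\cdot)-P^\eps_{s_\infty}(u_0',\cdot)\|_\TV\le\frac\iota3+\Big(\frac{2\mathsf d(0)}R\Big)^p+C(R,n_0)\,\mathsf d(0).
\]
Since $\mathsf d(0)\le2\iota'$, this is at most $\iota$ for small $\iota'$. The distance does not increase at later times. \qed

\subsection{Proof of Lemma~\ref{l:fixed}}
We first show that $u^\eps(s)\to u_0$ in $\Bb$ in probability as $s\to0$, uniformly in $\eps$. Take $y$ as in the previous proof, and let $\tau$ be its exit time from the ball of radius $R/2$. By \eqref{exit}, we can make $\mathbb P(\tau\le s)$ as small as we like by taking $R$ large and then $s$ small. For $s\le1$, the bound \eqref{Ul} gives
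\[
\E\sum_{l\ge n}U_l(s\wedge\tau)\le\sum_{l\ge n}U_l(0)+C_R4^{-n}.
\]
We have $y_0=\bPi(u_0-g(y_0))$ and $\|\Pi_jg\|_\infty\les2^{(\beta-\gamma)j}$. So the right side tends to zero as $n\to\infty$, uniformly in $\eps$. By \eqref{tail}, the high frequencies of $u^\eps(s)$ are uniformly small in $\Bb$. The low frequencies converge by the tightness in Lemma~\ref{l:tight}.

The Markov property gives
\[
\|P^\eps_{t+s}(u_0,\cdot)-P^\eps_t(u_0,\cdot)\|_\TV\le\E\,\|P^\eps_t(u^\eps(s),\cdot)-P^\eps_t(u_0,\cdot)\|_\TV .
\]
Given $\iota>0$, Lemma~\ref{l:couple} now yields $s_0\in(0,1)$ such that this is at most $\iota$ for all $s\le s_0$ and $t\ge t_0$. This is the equicontinuity. Averaging over $s$ and using \eqref{comp}, we find
\[
P^\eps_t(u_0,\{|u|_*>L\})\le\iota+\frac1{s_0}\int_0^{s_0}P^\eps_{t+s}(u_0,\{|u|_*>L\})\,ds\le\iota+\frac{C(t,u_0)}{s_0L}.
\]
This proves tightness. \qed

\subsection{Proof of Lemma~\ref{l:small}}
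By Lemma~\ref{l:couple} there is $\iota'>0$ such that, for any two initial data of norm at most $\iota'$, the laws at all times $t\ge1$ are within $\frac12$ in total variation. Run two independent solutions from $u_0$ and $u_0'$. Let $\Omega_T$ be the event that, at some time $t\le T$, both have norm at most $\iota'$ in $\Bb$. It suffices to bound $\mathbb P(\Omega_T)$ from below for some $T$. Indeed, the strong Markov property at the first such time then bounds the distance at all times after $T+1$ by $1-\frac12\mathbb P(\Omega_T)$.

We modify each copy of the system in Proposition~\ref{pr:energy}. We take $\lambda_l=\mu+4^n\mathbf 1_{l\le n}$ in \eqref{yeq}, and add the force
\[
-4^nDZ\big[(\mathbf 1_{l\le n}y_l)_l\big]
\]
to \eqref{reg}. The two changes cancel in the equation for $v$, so \eqref{energy} is unaffected. The moment bounds on $\mu$ still hold, uniformly in $n$.

By \eqref{Ul}, the drift of $U$ is now at most $C-c4^nU$. Thus $\int_0^T\E U\,dt\les4^{-n}(1+T)$. By H\"older's inequality, $\E\int_0^T\mu^2\|y\|^2dt\to0$ as $n\to\infty$, uniformly in $\eps$. Since $\|u\|_\Bb\les\|\nabla v\|_2+\|y\|$, the bound \eqref{energy} gives
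\[
\E\int_0^T\big(\|u\|_\Bb^2+\|u'\|_\Bb^2\big)dt\le C(L+1)+o(1),\qquad n\to\infty .
\]
We choose $T$ large and then $n$ large. By Chebyshev's inequality, $\Omega_T$ has probability at least $\frac12$ for the modified system.

By \eqref{CM}, the added force is $\sigma h$ with $\|h\|_2\les8^n$. The Girsanov density of the modified pair on $[0,T]$ therefore has second moment at most $C(n,T)$. The Cauchy--Schwarz inequality gives $\mathbb P(\Omega_T)\ge1/(4C(n,T))$ for the original pair. \qed

\appendix

\section{Dissipation lemma}

\begin{lemma}\label{l:diss}
If $c_0=c_0(p)>0$ is small enough, then for all smooth $y$ and all $l\ge0$,
\[
\int|y|^{p-2}y\cdot\Aa_ly\le-\frac12\int|y|^{p-2}|\nabla y|^2-\frac{c_0}2\,4^l\|y\|_p^p .
\]
\end{lemma}

\begin{proof}
Let $\mathcal I=\int|y|^{p-2}|\nabla y|^2$. The Laplacian contributes at most $-\mathcal I$. With $w=|y|^{p/2-1}y$ we have $|y(x)-y(x')|^p\les|w(x)-w(x')|^2$, and so $\|y(\cdot-\zeta)-y\|_p^p\les|\zeta|^2\mathcal I$. The kernel of $S_{l-3}$ has integral one, which gives $\|y-S_{l-3}y\|_p^p\les4^{-l}\mathcal I$. By H\"older's and Young's inequalities,
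\[
\int|y|^{p-2}y\cdot S_{l-3}y\ge\tfrac12\|y\|_p^p-C4^{-l}\mathcal I .
\]
It remains to choose $c_0\le1/(2C)$.
\end{proof}

\section{Regularity lemma}

We adapt the iteration of \cite{CKN}, in the form given by Kukavica \cite{Kuk}, to a force which is controlled non-locally by the dissipation. Around a point $(t_0,x_0)$, write $Q_r=(t_0-r^2,t_0+r^2)\times B_r(x_0)$.

\begin{lemma}\label{l:eps}
There is $\eps_*>0$ with the following property. Let $v\in L^\infty_tL^2\cap L^2_tH^1$ be divergence free on $(0,T)\times\T$, let $\pi\in L^2_tL^{3/2}$, and assume \eqref{limit} and \eqref{lei}. If
\begin{equation}\label{crit}
\limsup_{r\to0}\frac1r\int_{Q_r}|\nabla v|^2<\eps_*,
\end{equation}
then $\int_{B_r(x)}|v(t)|^2\les r^{1+2\delta}$ for all small $r$, all $x$ near $x_0$, and almost all $t$ near $t_0$.
\end{lemma}

\begin{proof}
Define the scale-invariant quantities
\begin{gather*}
\Xi(r)=\frac1r\operatorname*{ess\,sup}_{|t-t_0|<r^2}\int_{B_r}|v|^2+\frac{\fm(Q_r)}r,\qquad E(r)=\frac1r\int_{Q_r}|\nabla v|^2\le\Xi(r),\\
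\Theta(r)=\frac1r\|\pi\|_{L^2_tL^{3/2}(Q_r)},\qquad F(r)=\frac{\ff(Q_r)}r .
\end{gather*}

\emph{One step.} Let $r=\vartheta R$ with $\vartheta\le\frac14$. Quantities without an argument are evaluated at $R$. By the Sobolev--Poincar\'e inequality and interpolation,
\begin{equation}\label{interp}
\|v\otimes v-\overline{v\otimes v}\|_{L^2_tL^{3/2}(Q_R)}\les R(\Xi E)^{1/2},\qquad \|v\|_{L^2_tL^3(Q_R)}\les R\,\Xi^{1/2},
\end{equation}
where the bar denotes the mean over $B_R$ at fixed time.

Let $\mathsf h$ be the heat kernel of $\R^3$. In \eqref{lei} we take $\phi$ to be $r^2\mathsf h(t_0+2r^2-t,x-x_0)$ times a cut-off which is supported in $Q_R$ and equals one on $Q_{R/2}$. We use only times $t<t_0+r^2$. Then $\phi\gtrsim r^{-1}$ on $Q_r$, and
\[
\phi\les r^{-1},\qquad |\nabla\phi|\les r^{-2},\qquad |(\partial_t+\Delta)\phi|\les r^2R^{-5}.
\]
Since $\dv v=0$, we may subtract the mean of $|v|^2$ in the cubic term. With \eqref{interp} we obtain
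\[
\Xi(r)\les\vartheta^2\Xi+\vartheta^{-2}\big(E^{1/2}\Xi+\Theta\,\Xi^{1/2}+F^{1/2}\Xi^{1/2}\big)+\vartheta^{-1}F .
\]
On $B_R$, the pressure is the sum of a harmonic function and of
\[
(-\Delta_{\R^3})^{-1}\dv\dv\big(\mathbf 1_{B_R}(v\otimes v-\overline{v\otimes v}-f)\big).
\]
The Calder\'on--Zygmund estimate and the interior bound for harmonic functions give
\[
\Theta(r)\les\vartheta\Theta+\vartheta^{-1}\big((\Xi E)^{1/2}+F^{1/2}\big).
\]
Set $\Psi=\Xi+\vartheta^{-6}\Theta^2$. By Young's inequality,
\[
\Psi(\vartheta R)\le\big(C\vartheta+C_\vartheta(E^{1/2}+E)\big)\Psi(R)+C_\vartheta F(R).
\]
Since $2\delta<1$, we can fix $\vartheta$ and then $\eps_*$ such that
\begin{equation}\label{step}
E(R)\le\eps_*\quad\Longrightarrow\quad\Psi(\vartheta R)\le\tfrac12\vartheta^{2\delta}\Psi(R)+CF(R).
\end{equation}

\emph{The force.} Fix $r_0\le1$ with $Q_{2r_0}\subset(0,T)\times\T$, and let $r_n=\vartheta^nr_0$. Suppose that for some $L\ge1$ and $n\ge1$,
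\begin{equation}\label{hyp}
\Psi(r_m)\le L\vartheta^{2\delta m}\qquad\text{for all }m\le n .
\end{equation}
In $I*\fm$ we split the source into the ball $B_{r_{n-1}}$, the annuli $B_{r_m}\setminus B_{r_{m+1}}$ for $m<n-1$, and the complement of $B_{r_0}$. By \eqref{limit},
\[
F(r_n)\les r_n^2\sum_{m<n}r_m^{\delta-3}\,\fm(Q_{r_m})+r_n^2\les r_n^\delta L\vartheta^{2\delta n}+r_n^2 .
\]
Here we used $3\delta<2$. The constants depend on $r_0$ and on the total masses of $\fm$ and $\mathfrak u$. By \eqref{step}, there is $n_1$ such that if $n\ge n_1$ and $E(r_n)\le\eps_*$, then \eqref{hyp} extends from $n$ to $n+1$ with the same $L$. The integer $n_1$ does not depend on $L$, and it is uniform over centres in $Q_{r_0}$.

\emph{Iteration.} At the centre $(t_0,x_0)$, condition \eqref{crit} gives $E(r_n)\le\eps_*$ for all large $n$. Hence \eqref{hyp} holds there for all $n$, with some finite $L$.

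Now move the centre to any point of $Q_{r_{n_2}}$, where $n_2\ge n_1$. For $1\le m\le n_2$, the new cylinder of radius $r_m$ lies in the old cylinder of radius $r_{m-1}$. For $m=0$ we use the global norms. So \eqref{hyp} holds at the new centre up to $n_2$, with a constant $L'$ that does not depend on $n_2$.

Choose $n_2$ such that $L'\vartheta^{2\delta n_2}\le\eps_*$. For $n\ge n_2$, the bound \eqref{hyp} itself then implies $E(r_n)\le\eps_*$, so the induction continues for all $n$. Thus $\Xi(r)\les r^{2\delta}$ uniformly over these centres, which is the claim.
\end{proof}

\section{Symbolic index}
\begin{center}
\begin{tabular}{ll}
\hline
Symbol & Meaning\\
\hline
$\kappa,\alpha,\beta$ & Roughness of the solution and of the spaces $C^{-\alpha}$, $\Bb$\\
$\delta,\eta,\gamma$ & Exponents gained from sub-criticality\\
$\rho$ & Leray mollifier at length $\eps$\\
$y,\ U_l,\ \Aa_l$ & Auxiliary fields, their weighted norms and their generators\\
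$\Zz^\nu,\Hh^\nu,\Rr^\nu,\Nn^\nu$ & Correctors, drifts, residuals and noise coefficients\\
$Z,N,M$ & Normal form\\
$v,f,\mu$ & Remainder, its stress, and the friction\\
$V,\ I$ & Lyapunov function and Riesz kernel\\
\hline
\end{tabular}
\end{center}

\begin{thebibliography}{99}
\bibitem{Agr} A.~Agresti. Fractal dimension of singular times for SPDEs: energy bounds, criticality, and weak-strong uniqueness. arXiv:2602.21981.
\bibitem{BC} B.~Bringmann and S.~Cao. Global well-posedness of the stochastic Abelian-Higgs equations in two dimensions. arXiv:2403.16878.
\bibitem{BKS} O.~Butkovsky, A.~Kulik and M.~Scheutzow. Generalized couplings and ergodic rates for SPDEs and other Markov models. \emph{Ann. Appl. Probab.} 30 (2020).
\bibitem{CKN} L.~Caffarelli, R.~Kohn and L.~Nirenberg. Partial regularity of suitable weak solutions of the Navier--Stokes equations. \emph{Comm. Pure Appl. Math.} 35 (1982).
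\bibitem{CMW} A.~Chandra, A.~Moinat and H.~Weber. A priori bounds for the $\Phi^4$ equation in the full sub-critical regime. \emph{Arch. Ration. Mech. Anal.} 247 (2023).
\bibitem{DD02} G.~Da Prato and A.~Debussche. Two-dimensional Navier--Stokes equations driven by a space-time white noise. \emph{J. Funct. Anal.} 196 (2002).
\bibitem{DD03} G.~Da Prato and A.~Debussche. Ergodicity for the 3D stochastic Navier--Stokes equations. \emph{J. Math. Pures Appl.} 82 (2003).
\bibitem{DO} A.~Debussche and C.~Odasso. Markov solutions for the 3D stochastic Navier--Stokes equations with state dependent noise. \emph{J. Evol. Equ.} 6 (2006).
\bibitem{FR02} F.~Flandoli and M.~Romito. Partial regularity for the stochastic Navier--Stokes equations. \emph{Trans. Amer. Math. Soc.} 354 (2002).
\bibitem{FR08} F.~Flandoli and M.~Romito. Markov selections for the 3D stochastic Navier--Stokes equations. \emph{Probab. Theory Related Fields} 140 (2008).
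\bibitem{GoJ} P.~Gon\c calves and M.~Jara. Nonlinear fluctuations of weakly asymmetric interacting particle systems. \emph{Arch. Ration. Mech. Anal.} 212 (2014).
\bibitem{GIP} M.~Gubinelli, P.~Imkeller and N.~Perkowski. Paracontrolled distributions and singular PDEs. \emph{Forum Math. Pi} 3 (2015).
\bibitem{GJ} M.~Gubinelli and M.~Jara. Regularization by noise and stochastic Burgers equations. \emph{Stoch. Partial Differ. Equ. Anal. Comput.} 1 (2013).
\bibitem{HaiN} M.~Hairer. Convergence of Markov processes. Lecture notes, 2010.
\bibitem{Hai} M.~Hairer. A theory of regularity structures. \emph{Invent. Math.} 198 (2014).
\bibitem{HM} M.~Hairer and J.~Mattingly. Yet another look at Harris' ergodic theorem for Markov chains. \emph{Progr. Probab.} 63 (2011).
\bibitem{HR} M.~Hairer and T.~Rosati. Global existence for perturbations of the 2D stochastic Navier--Stokes equations with space-time white noise. arXiv:2301.11059.
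\bibitem{HZ} M.~Hairer and W.~Zhao. Ergodicity of 2D singular stochastic Navier--Stokes equations. arXiv:2411.03482.
\bibitem{HZZ} M.~Hofmanov\'a, R.~Zhu and X.~Zhu. Global existence and non-uniqueness for 3D Navier--Stokes equations with space-time white noise. arXiv:2112.14093.
\bibitem{Kuk} I.~Kukavica. Partial regularity results for solutions of the Navier--Stokes system. \emph{London Math. Soc. Lecture Note Ser.} 364 (2009).
\bibitem{LR} G.~Lebeau and L.~Robbiano. Contr\^ole exact de l'\'equation de la chaleur. \emph{Comm. Partial Differential Equations} 20 (1995).
\bibitem{LZ} H.~L\"u and X.~Zhu. Non-unique ergodicity for the 2D stochastic Navier--Stokes equations with derivative of space-time white noise. arXiv:2402.13743.
\bibitem{MW} A.~Moinat and H.~Weber. Space-time localisation for the dynamic $\Phi^4_3$ model. \emph{Comm. Pure Appl. Math.} 73 (2020).
\bibitem{NVW} J.~van Neerven, M.~Veraar and L.~Weis. Stochastic evolution equations in UMD Banach spaces. \emph{J. Funct. Anal.} 255 (2008).
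\bibitem{Oda} C.~Odasso. Exponential mixing for the 3D stochastic Navier--Stokes equations. \emph{Comm. Math. Phys.} 270 (2007).
\bibitem{ZZ15} R.~Zhu and X.~Zhu. Three-dimensional Navier--Stokes equations driven by space-time white noise. \emph{J. Differential Equations} 259 (2015).
\bibitem{ZZ17} R.~Zhu and X.~Zhu. Strong-Feller property for Navier--Stokes equations driven by space-time white noise. Preprint, 2017.
\end{thebibliography}

\end{document}
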